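\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\<{\langle}\def\>{\rangle}
\def\E{\mathbb{E}}\def\R{\mathbb{R}}\def\Tor{\mathbb{T}}
\def\eps{\varepsilon}\def\ind{\mathbf{1}}
\def\Ball{{\sf B}}\def\SDP{{\sf SDP}}\def\gap{{\sf gap}}\def\val{{\sf val}}
\def\Loss{{\sf L}}\def\Risk{{\sf R}}\def\cl{{\sf c}}
\def\sT{{\sf T}}\def\sU{{\sf U}}\def\sN{{\sf N}}
\def\bi{{\boldsymbol i}}\def\btau{{\boldsymbol\tau}}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}\def\cT{\mathcal{T}}
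\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Pois}{Poisson}
\DeclareMathOperator*{\avg}{avg}

\title{Local Algorithms Match Semidefinite Programs\\ of Subexponential Size on Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fan and Montanari suggested that, for inference on sparse random graphs, semidefinite
programs (SDPs) are no more powerful than local algorithms helped by a little side
information. We prove a general form of this conjecture. It covers every planted factor
graph model with finitely many labels and bounded average degree, at every signal
strength. It applies to every SDP of size up to $e^{cn}$ whose feasible set does not depend
on the data and whose objective is an average of bounded local terms, and hence to the
sum-of-squares hierarchy up to linear degree.

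First, if the program is invariant under renaming the vertices, then the output of some
nearly optimal solution is reproduced by a local algorithm of constant radius that is shown
an arbitrarily small fraction of the hidden labels. Second, with or without invariance, no
such program can guarantee a smaller estimation error than belief propagation. In
particular, finding one hidden community below the threshold $\lambda=1/e$ requires SDPs of
exponential size. The bound $e^{cn}$ is optimal up to the value of $c$.
\end{abstract}

\section{Introduction}

A semidefinite program (SDP) ties all the variables of a problem together through one
global constraint. A local algorithm decides at each vertex of a graph after inspecting a
neighborhood of bounded radius. On worst-case inputs the first method is far stronger. On
sparse random inputs the two seem to run into the same barriers, as two examples show.

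In the \emph{sparse hidden clique problem}, a fraction $\kappa$ of the vertices forms a
community with a higher edge density. For small $\kappa$ and large degrees, belief
propagation (BP) finds the community when a signal-to-noise ratio $\lambda$ exceeds $1/e$,
and all local algorithms fail below this value. Exhaustive search succeeds at much smaller
$\lambda$ \cite{Mon15,HWX18}. No efficient SDP is known to enter this gap.

In the \emph{stochastic block model}, the vertices are split into several hidden groups. The
best accuracy available to efficient algorithms is predicted to be that of BP, once a few
revealed labels break the symmetry between the groups \cite{DKMZ11}. The bisection SDP comes
close to the BP threshold \cite{MS16,JMR16}, and more elaborate SDPs reach it
\cite{BMR21,DDNS21}. None is known to do better than BP.

Fan and Montanari \cite{FM17} proposed, informally, that this is a general law: SDPs,
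including strong hierarchies, extract from a sparse random graph only what a local algorithm
with a little side information can extract. They asked whether local algorithms can
approximately solve SDPs over a broad class of graph models. For one program, the bisection
relaxation on Erd\H{o}s--R\'enyi graphs, they showed that a local algorithm comes within a
factor $8/9$ of the optimum.

We prove such a law for all sparse planted models with finitely many labels. We allow
arbitrary SDPs in the sense of extended formulations \cite{Yan91,LRS15}: the feasible set is
any projection of a spectrahedron, and the data enter through the objective.
\begin{description}
\item[Locality of SDPs.] Every symmetric program of size at most $e^{cn}$ has an
$\eps$-optimal solution whose output is computed, up to average error $\eps$, by a local
algorithm that sees less than an $\eps$ fraction of the labels. The radius depends neither
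on $n$ nor on the feasible set.
\item[Optimality of belief propagation.] No program of that size, symmetric or not,
guarantees a smaller error than BP with vanishing side information. This holds on both sides
of the Kesten--Stigum threshold, and we assume nothing about uniqueness or stability of BP
fixed points.
\item[The hidden clique threshold.] For $\lambda<1/e$, SDPs need size $e^{\Omega(n)}$ to find
a sparse hidden community.
\end{description}

The proof compares the planted graph with a random rewiring of it that preserves all
neighborhoods up to a large depth. On the rewired graph, convexity and symmetry alone produce
a local near-optimal solution. Side information makes the BP fixed point stable, and we
deduce that polynomials of small linear degree can hardly tell the two graphs apart. Finally,
primal and dual solutions of a small SDP can be approximated by positive semidefinite
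polynomials of such degree, so the SDP cannot tell them apart either.

\section{Main results}\label{sec:results}

A \emph{model} consists of a prior $p_0$ on a set of labels $[q]$ and finitely many
\emph{kinds} of factors. Kind $a$ has an arity $k_a\ge1$ and a weight
$\psi_a:[q]^{k_a}\to[0,\infty)$. The variables $i\in[n]$ receive i.i.d.\ hidden labels
$\sigma_i\sim p_0$. Then, independently for each $a$ and each
$(i_1,\dots,i_{k_a})\in[n]^{k_a}$, we create
\[
\Pois\big(n^{1-k_a}\,\psi_a(\sigma_{i_1},\dots,\sigma_{i_{k_a}})\big)
\]
factors of kind $a$, each with its $j$th \emph{port} joined to $i_j$. The observation is the
resulting bipartite graph $G$ of variables and factors, which we jointly call \emph{nodes}.
This covers Erd\H{o}s--R\'enyi graphs, graph and hypergraph block models, and planted
constraint satisfaction problems with or without noise. We write $G^\delta$ for $G$ with each
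label revealed independently with probability $\delta$.

Let $\Ball_\ell(i;G)$ be the ball of radius $\ell$ rooted at $i$, with its kinds and port
numbers. A ball is \emph{named} if its variables also keep their indices in $[n]$.

\begin{definition}\label{def:program}
A compact convex set $K$ has {\bf size} at most $R$ if it is an affine image of
$\{Z\in\mathcal A:Z\succeq0\}$, for an affine space $\mathcal A$ of symmetric $R\times R$
matrices. A {\bf program} with parameters $(\ell,k,m)$ consists of a nonempty set $K$ of this
form and of affine maps
\[
\phi(H;\cdot):K\to[-1,1],\qquad y(H_1,\dots,H_k;\cdot):K\to[-1,1]^m,
\]
indexed by named balls of radius $\ell$. Its objective and value are
\[
\Phi(G,X)=\frac1n\sum_{i=1}^n\phi(\Ball_\ell(i;G);X),\qquad \SDP(G)=\max_{X\in K}\Phi(G,X).
\]
Its {\bf output} at $\bi\in[n]^k$ is
$y_\bi(G,X)=y(\Ball_\ell(i_1;G),\dots,\Ball_\ell(i_k;G);X)$. A point $X\in K$ is
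{\bf $\eps$-optimal} if $\Phi(G,X)\ge\SDP(G)-\eps$.

The program is {\bf symmetric} if, for every permutation $\tau$ of $[n]$ and every $X\in K$,
some point $\tau X\in K$ satisfies $\phi(\tau H;\tau X)=\phi(H;X)$ and
$y(\tau H_1,\dots,\tau H_k;\tau X)=y(H_1,\dots,H_k;X)$ for all balls. No symmetry is required
of $\mathcal A$.
\end{definition}

\begin{example}
The program of \cite{FM17} has $K=\{X\succeq0:X_{ii}=1\}$ and local terms
$\sum_{j\sim i}X_{ij}-\frac dn\sum_jX_{ij}$. Dropping the terms of vertices whose degree
exceeds a large constant changes the objective by an arbitrarily small amount, uniformly over
$K$, with high probability. After rescaling, we obtain a symmetric program. Its output can
include both the entries $X_{i_1i_2}$ and the local terms themselves.

One may instead take for $K$ the sum-of-squares relaxation of degree $\alpha n$, whose size is
at most $e^{cn}$ for small $\alpha$. The objective may use non-backtracking walks of bounded
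length or any other local statistics. Constraints that depend on $G$ are covered in penalized
form.
\end{example}

\begin{definition}
A {\bf radius-$r$ local algorithm} is a function $F$ of $k$ unnamed balls of radius $r$, with
their revealed labels, taking values in $[-1,1]^m$. We write
$F_\bi(G^\delta)=F(\Ball_r(i_1;G^\delta),\dots,\Ball_r(i_k;G^\delta))$.
\end{definition}
A point of $K$ may have exponentially many coordinates. For this reason we ask the local
algorithm for the output of a feasible point, and not, as in \cite{FM17}, for the whole point.
Below, $\avg_\bi$ is the average over $\bi\in[n]^k$.

\subsection{Locality of semidefinite programs}

\begin{theorem}\label{thm:local}
Fix a model, parameters $(\ell,k,m)$, and $\eps>0$. There exist $\delta\in(0,\eps)$ and
$r,c,C>0$ such that the following holds for all large $n$. For every symmetric program of
size at most $e^{cn}$ there is a radius-$r$ local algorithm $F$ such that, with probability
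at least $1-C/n$, some $X\in K$ satisfies
\[
\Phi(G,X)\ge\SDP(G)-\eps,\qquad \avg_\bi\big\|y_\bi(G,X)-F_\bi(G^\delta)\big\|_\infty\le\eps .
\]
The algorithm $F$ belongs to a finite list that depends neither on $n$ nor on the program.
\end{theorem}

\subsection{Optimality of belief propagation}

The graph $G^\delta$ converges locally to a multitype Galton--Watson tree $T^\delta$ with
partially revealed labels (Section \ref{sec:defs}). Let $\Loss:[-1,1]^m\times[q]^k\to\R$ be a
loss, convex and Lipschitz in its first argument. For independent copies
$T_1^\delta,\dots,T_k^\delta$ with root labels $s_1,\dots,s_k$, set
\[
\Risk(\delta)=\E\min_{y}\E\big[\Loss(y,s_1,\dots,s_k)\mid T^\delta_1,\dots,T^\delta_k\big],
\qquad \Risk_{\rm BP}=\lim_{\delta\downarrow0}\Risk(\delta).
\]
The limit exists by monotonicity. BP started from uninformative messages computes the
posteriors on these trees, so $\Risk_{\rm BP}$ is the error of BP with vanishing side
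information. The case $k=1$ covers estimating labels, and $k=2$ covers deciding whether two
vertices belong to the same group.

\begin{theorem}\label{thm:BP}
Fix a model, $(\ell,k,m)$, a loss $\Loss$, and $\eps>0$. There is $c>0$ such that, for all
large $n$, every program of size at most $e^{cn}$ satisfies
\[
\E\Big[\max_{X\ \eps\text{\rm-optimal}}\ \avg_\bi\,
\Loss\big(y_\bi(G,X),\sigma_{i_1},\dots,\sigma_{i_k}\big)\Big]\ \ge\ \Risk_{\rm BP}-\eps .
\]
\end{theorem}
The left side is the error that the program guarantees when solved to accuracy $\eps$.

\begin{remark}
With any fixed ridge penalty, both theorems apply to the \emph{exact} maximizer. Suppose the
outputs $y_\bi(X)$ do not depend on $G$, and let $\hat X$ maximize
$\Phi(G,X)-\gamma\avg_\bi\|y_\bi(X)\|_2^2$, where $\gamma>0$. After adding a variable
$z\in[\avg_\bi\|y_\bi\|_2^2,\,m]$ and rescaling, this is a program whose size is larger by
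$O(n^k)$. By strong concavity, every point within $\eps$ of the penalized optimum has
$\avg_\bi\|y_\bi(X)-y_\bi(\hat X)\|_2^2\le\eps/\gamma$.
\end{remark}

\begin{remark}
The size bound cannot be improved beyond the value of $c$. Take uniform labels $\pm1$ and two
kinds with $\psi_\pm(s)=d\,\ind\{s_1s_2s_3=\pm1\}$. For small $\delta$, the root label of
$T^\delta$ is determined with probability at most $2\delta$ and is otherwise uniform. Thus
$\Risk_{\rm BP}=1$ for the square loss. By a union bound, the number of equations satisfied by
$x\in\{\pm1\}^n$ minus the number violated is $dn(\<x,\sigma\>/n)^3+O(n\sqrt d)$, uniformly in
$x$. Hence the simplex on $\{\pm1\}^n$, of size $2^n$, guarantees error $O(d^{-1/2})$.

Gaussian elimination also beats BP in this model. Linear programs with data-dependent
constraints can simulate any polynomial-time algorithm, so the requirement that $K$ be fixed
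cannot simply be dropped.
\end{remark}

\subsection{The sparse hidden clique problem}

Let $\sigma_i\in\{0,1\}$ equal $1$ with probability $\kappa$. Take one kind of arity two, with
$\psi(1,1)=a/2$ and $\psi=b/2$ otherwise, where $a>b>0$. Edges then have density $a/n$ inside
the community and $b/n$ elsewhere. As in \cite{Mon15}, put
$\lambda=\kappa^2(a-b)^2/((1-\kappa)b)$.

\begin{corollary}\label{cor:clique}
Let $\lambda<1/e$, $\ell\ge1$ and $\eps>0$. There is $c>0$ such that, for large $n$, every
program with parameters $(\ell,1,1)$ and size at most $e^{cn}$ satisfies
\[
\E\Big[\max_{X\ \eps\text{\rm-optimal}}\ \frac1n\sum_i\big(y_i(G,X)-\sigma_i\big)^2\Big]
\ge\kappa\Big(1-\frac{e\kappa}{1-\kappa}\Big)-\eps .
\]
\end{corollary}
The estimator $y\equiv0$ has error $\kappa$, so for small $\kappa$ almost nothing is gained.
The proof is in Appendix \ref{app:clique}.

\section{Further related work}

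The SDP value on sparse random instances has mostly been studied one relaxation at a time
\cite{MS16,FM17,MOSW22}. For the local statistics hierarchy \cite{BMR21}, lower bounds at
degree two in the labels appear in \cite{BMR21,BBKMW21,KY24}. The last two papers develop the
idea of planting a structure in a regular graph so that it is hard to detect, and we borrow
their word \emph{quiet}. The opposite direction, in which SDPs simulate message passing, is
treated for dense matrices in \cite{IS24}.

For low-degree polynomials, the Kesten--Stigum threshold is known to be a barrier in block
models \cite{HS17,SW25}, and approximate message passing is optimal in the spiked Wigner model
\cite{MW22,FJSW26}. Our Lemma \ref{lem:equiv} is a simple sparse relative of the reduction to
tree polynomials in \cite{MW22}. A general link between sum-of-squares and low-degree spectral
methods was found in \cite{HKPRSS17}.

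Lower bounds against all SDPs were obtained for worst-case instances in \cite{LRS15}, and
against all linear programs for random refutation in \cite{BR20}. Recent work gives
exponential or nearly exponential worst-case bounds for SDPs \cite{Ope26,KL26,BI26}. We take
from \cite{Ope26,KL26} the principle that a positive semidefinite function acquires a nearly
low-degree square root after averaging. Lemma \ref{lem:torus} is a variant of
\cite[Lemma 3.3]{KL26}, and the first step of its proof is modeled on theirs. An approximation
theorem for the factors also underlies \cite{BI26}. We need continuous coordinates, the $L^4$
norm and an exponential rate, so we give a full proof. Its last step is a complex-analytic
argument of the kind used in \cite{EI20}.

The rewiring is the colored configuration model of Bordenave and Caputo \cite{BC15}. The use
of a few revealed labels to control posterior correlations goes back to \cite{Mon08}.

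\section{Notation}

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\<A,B\>=\Tr(AB^\top)$, and $I$ for the
identity matrix. The $L^p$ norm of a matrix-valued function $f$ is that of $|f|$. The falling
factorial is $(M)_j=M(M-1)\cdots(M-j+1)$. The letters $C,c$ denote positive constants that may
change from line to line and never depend on $n$ or on the program. Throughout, $n$ is large.

\section{Locality: Theorems \ref{thm:local} and \ref{thm:BP}}

We first define the rewired graph. We then state five lemmas and deduce the two theorems.

\subsection{Local limits and rewiring: Definitions}\label{sec:defs}

The root of the limit tree is a variable with label drawn from $p_0$. Consider a variable with
label $s$, a kind $a$, a port $j$, and labels $s_1,\dots,s_{k_a}$ with $s_j=s$. The variable
has $\Pois(\psi_a(s_1,\dots,s_{k_a})\prod_{l\ne j}p_0(s_l))$ child factors of kind $a$ attached
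through port $j$, whose other ports hold new variables with labels $s_l$. We obtain $T^\delta$
by hiding each label with probability $1-\delta$. We use three standard facts; see \cite{AL07}
for background.
\begin{itemize}
\item[(T1)] The empirical law of the balls of $(G^\delta,\sigma)$ of any fixed radius converges
in probability to the corresponding law on the tree. The same holds around factors and edges,
with the tree rooted accordingly. Ball sizes have bounded second moments.
\item[(T2)] The tree is unimodular. In particular, a property that holds almost surely at the
root holds almost surely at all variables.
\item[(T3)] Given $T^\delta$, the labels form a Markov chain indexed by the tree. Its law is the
almost sure limit of the posteriors given finite balls, and does not depend on the position of
the root.
\end{itemize}

Order the factors of $G$, and the half-edges at each variable, uniformly at random. The
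\emph{depth-$j$ view} from a node is the unnamed tree of non-backtracking walks of length at
most $j$ from it, with kinds, port numbers and revealed labels. Fix a depth $\varrho\ge2$. The
\emph{type} of a node is its depth-$\varrho$ view. The \emph{color} of an edge, and of its two
halves, consists of its port number and the depth-$(\varrho-1)$ views from its two endpoints,
looking away from the edge. A type determines the colors at the node, and a color determines
the degrees of both endpoints. Induction on the depth gives, as in \cite{BC15}:
\begin{itemize}
\item[(R)] If the half-edges at variables are rejoined to the half-edges at factors in any
color-preserving way, all types and colors stay the same.
\end{itemize}
Let $\cD$ record the nodes, their types and their colored half-edges, but not how the half-edges
are joined. We will keep only a finite set $\cC$ of colors. What remains of $\cD$ is then a
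frame in the following sense, with $+$ and $-$ denoting the variable and factor sides.

\begin{definition}
A {\bf frame} consists of disjoint sets $\cH_\cl^+,\cH_\cl^-$ of $M_\cl$ half-edges each, for
$\cl\in\cC$, with the half-edges grouped into nodes. It is {\bf $B$-bounded} if $|\cC|\le B$,
each node has at most $B$ half-edges, and $n/B\le M_\cl\le Bn$.

A {\bf wiring} $\pi$ is a perfect matching of $\cH_\cl^+$ with $\cH_\cl^-$ for every $\cl$, and
$Q$ is the uniform law on wirings. A function of $\pi$ is a polynomial of {\bf degree} at most
$D$ if it is a linear combination of indicators $\ind\{H\subseteq\pi\}$ of partial matchings $H$
with at most $D$ edges. A law $P$ on wirings is {\bf $B$-quiet} if
\begin{equation}\label{eq:quiet}
|\E_Pf|\le n^B\exp\big(BD^{3/2}n^{-1/2}\big)\,\|f\|_{L^2(Q)}
\qquad\text{whenever }\deg f\le D\le n/B .
\end{equation}
\end{definition}

Let $G_\pi$ be the graph with the nodes of $G$ and the edges of $\pi$. A node is \emph{cut} if it
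has lost a half-edge of color outside $\cC$. The \emph{class} of a node records whether it is a
variable or a factor (and of which kind), whether it is cut, and the multiset of colors of its
remaining half-edges. There are finitely many classes. An \emph{automorphism} is a permutation of
the nodes and remaining half-edges that preserves incidence, classes and colors. A
\emph{decorated ball} is an unnamed ball of $G_\pi$ with its classes and colors.

\subsection{Key lemmas}

\begin{lemma}[The planted graph is nearly quiet]\label{lem:coupling}
For almost every $\delta\in(0,1)$ and every $\eta>0$, there are an arbitrarily large depth
$\varrho$, a finite set $\cC$ and a constant $B$ with the following property. There is a random
wiring $\pi$, defined jointly with $G^\delta$, that misses at most $\eta n$ edges of $G$ in
expectation. With probability tending to one over $\cD$, the frame is $B$-bounded and the law of
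$\pi$ given $\cD$ is $B$-quiet.
\end{lemma}

\begin{lemma}[Noise]\label{lem:noise}
Let $t\in(0,1]$. Every $B$-bounded frame has a Markov operator $\cT$ on its wirings that preserves
$Q$ and has the following properties.
\begin{itemize}
\item[(a)] It commutes with permutations of each set $\cH_\cl^\pm$, and does not increase degrees.
\item[(b)] For every $\pi$, each edge of $\pi$ is absent from $\pi'\sim\cT(\pi,\cdot)$ with
probability at most $C_0t^{1/3}$, where $C_0$ is universal.
\item[(c)] For all $f$ and $D$, the $L^2(Q)$ distance from $\cT f$ to the polynomials of degree at
most $D$ is at most $e^{-tD}\|f\|_{L^2(Q)}$.
\item[(d)] Let $A(\pi)$ be $R\times R$ matrices with $0\preceq A(\pi)\preceq I$. For every $D$ there
is a matrix polynomial $\tilde A$ of degree at most $D$ such that $\tilde A(\pi)\succeq0$ for
\emph{every} $\pi$ and $\|\cT A-\tilde A\|_{L^4(Q)}\le C_tRe^{-c_tD}$. Here $C_t,c_t>0$ depend only
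on $t$.
\end{itemize}
\end{lemma}

\begin{lemma}[Transfer]\label{lem:transfer}
For all $B,\eps>0$ there is $c>0$ such that the following holds. Let $P$ be a $B$-quiet law on a
$B$-bounded frame, and let $K$ have size at most $e^{cn}$. Let $\Psi(\pi,X)\in[-B,B]$ be affine in
$X\in K$ and of degree at most $B$ in $\pi$. Suppose that it changes by at most $Bj/n$ when $j$ edges
of $\pi$ are replaced. Then
\[
\Big|\E_P\max_{X\in K}\Psi(\pi,X)-\E_Q\max_{X\in K}\Psi(\pi,X)\Big|\le5\eps .
\]
\end{lemma}

\begin{lemma}[Invariant polynomials are local]\label{lem:equiv}
Let $u_\bi$, $\bi\in[n]^k$, be polynomials of degree at most $D$ with
$u_{\gamma\bi}(\gamma\pi)=u_\bi(\pi)$ for all automorphisms $\gamma$. Fix $\pi$. Among tuples whose
entries are at pairwise distance greater than $D$ in $G_\pi$, the value $u_\bi(\pi)$ depends only on
the decorated balls of radius $D$ around $i_1,\dots,i_k$.
\end{lemma}

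\begin{lemma}[Concentration]\label{lem:conc}
(a) Suppose that $f(G^\delta)$ changes by at most $Bj/n$ whenever the named radius-$r$ balls of only
$j$ variables change. Then $\Var f\le C/n$, where $C$ depends only on the model, $r$ and $B$.

(b) On a $B$-bounded frame, suppose that $f(\pi)$ changes by at most $Bj/n$ when $j$ edges are
replaced. Then $Q(|f-\E_Qf|>\eps)\le2e^{-c\eps^2n}$, where $c$ depends only on $B$.
\end{lemma}

We now derive the theorems. For a program and a local algorithm $F$, define
\begin{equation}\label{eq:gap}
\gap_F(G^\delta)=\SDP(G)-\max_{X\in K}\Big\{\Phi(G,X)
-\avg_\bi\|y_\bi(G,X)-F_\bi(G^\delta)\|_\infty\Big\}\in[0,2].
\end{equation}
Given permutations $\btau=(\tau_1,\dots,\tau_J)$ of $[n]$, the \emph{$\btau$-average} of a program
has feasible set $K^J$, local terms $J^{-1}\sum_j\phi(\tau_jH;X^j)$, and outputs
$J^{-1}\sum_jy(\tau_jH_1,\dots,\tau_jH_k;X^j)$.

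\begin{proposition}\label{prop:main}
Fix a model, $(\ell,k,m)$ and $\eps>0$. There are $\delta\in(0,\eps)$, $J$, $c>0$ and a finite set
$\cF$ of local algorithms with the following property. For every program of size at most $e^{cn}$
there are $\btau$ and $F\in\cF$ such that the $\btau$-average has $\E\,\gap_F(G^\delta)\le\eps$.
\end{proposition}

\begin{proof}
It suffices to obtain a bound $O(\eps)$, where $O(\cdot)$ hides constants depending only on $k$ and $m$.

\emph{Choice of constants.} Let $w_j(i)$ be the number of nodes in the depth-$j$ view from $i$. By
(T1), there is $W$ such that, with high probability, at most $\eps n$ variables have $w_\ell(i)>W$.
Choose $t$ with $C_0Wt^{1/3}\le\eps$, and then $D\ge\ell$ with $e^{-tD}\le\eps$. Choose $W'$ such
that, with high probability, at most $\eps n$ variables have $w_{2D}(i)>W'$. Apply Lemma
\ref{lem:coupling} with some $\delta<\eps$, with $\eta=\eps/W'$ and with $\varrho\ge\ell$. Let
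$J=\lceil\eps^{-2}\rceil$, and let $\tau_1,\dots,\tau_J$ be independent and uniform.

Run the $\btau$-average on $G_\pi$, setting $\phi=0$ and $y=0$ whenever a ball contains a cut node.
Let $\cF$ be the finite set of functions from $k$-tuples of decorated radius-$D$ balls to a fixed
finite $\eps$-net of $[-1,1]^m$. Formula (\ref{eq:gap}) then defines $\gap_F(\pi)$ for $F\in\cF$.
Evaluated on the wiring formed by the edges of $G$ itself, each $F\in\cF$ is a local algorithm of
radius $D+\varrho$. In Steps 1 and 2 we fix $\cD$ for which the conclusions of Lemma
\ref{lem:coupling} and the bound on $w_\ell$ hold.

\emph{Step 1: the uniform wiring.} For a permutation $\tau$, let $X^\tau(\pi)$ be an optimal point of
the original program on the renamed graph $\tau G_\pi$. We select it by a fixed rule that looks only
at the objective function. Then $X(\pi)=(X^{\tau_j}(\pi))_{j\le J}$ is optimal for the
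$\btau$-average. Denote its outputs by $z_\bi(\pi)$, and let $\bar z_\bi=\E_\btau z_\bi$. Each
$z_\bi(\pi)$ is an average of $J$ bounded i.i.d.\ vectors, so
$\E_\btau\|z_\bi-\bar z_\bi\|_\infty=O(\eps)$. Also $\bar z_{\gamma\bi}(\gamma\pi)=\bar z_\bi(\pi)$ for
every automorphism $\gamma$, because the $\tau_j$ are uniform.

By convexity, $\cT X(\pi)$ is feasible. By (R), the ball $\Ball_\ell(i;G_\pi)$ has at most $w_\ell(i)$
edges, and it is unchanged in $G_{\pi'}$ if all of them belong to $\pi'$. By Lemma \ref{lem:noise}(b),
passing to $\pi'\sim\cT(\pi,\cdot)$ therefore changes at most $2\eps n$ of these balls in expectation.
It follows that $\cT X(\pi)$ is $O(\eps)$-optimal for $G_\pi$, and that its outputs differ from
$\cT z_\bi(\pi)$ by $O(\eps)$ on average over $\bi$.

Let $u_\bi$ be the orthogonal projection of $\cT\bar z_\bi$ onto the polynomials of degree at most $D$.
By Lemma \ref{lem:noise}(c), $\|u_\bi-\cT\bar z_\bi\|_{L^2(Q)}=O(\eps)$. By Lemma \ref{lem:noise}(a),
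Lemma \ref{lem:equiv} applies to the family $u_\bi$. Degrees in $G_\pi$ are bounded, so all but a
vanishing fraction of tuples are well separated. Round the values $u_\bi(\pi)$ to the cube and then to
the net. For each $\pi$ this gives an element of $\cF$, and we conclude that
$\E_\btau\E_Q\min_{F\in\cF}\gap_F(\pi)=O(\eps)$. Since $\cF$ is finite, Lemma \ref{lem:conc}(b) lets us
exchange the minimum and the expectation:
\begin{equation}\label{eq:null}
\E_\btau\min_{F\in\cF}\E_Q\,\gap_F(\pi)=O(\eps).
\end{equation}

\emph{Step 2: the quiet wiring.} Both maxima in (\ref{eq:gap}) have the form required by Lemma
\ref{lem:transfer}. For the second, introduce a variable constrained to
$[\|y(H_1,\dots,H_k;X)-x\|_\infty,\,2]$ for each net point $x$ and each tuple of named balls that can
occur in some $G_\pi$. This adds polynomially many linear inequalities and makes the penalty affine.
Degrees are bounded, so a function of $k$ balls of bounded radius has bounded degree in $\pi$, and
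replacing $j$ edges affects at most $Cj$ balls. Hence, for small $c$, (\ref{eq:null}) also holds with
$Q$ replaced by the quiet law of $\pi$ given $\cD$.

\emph{Step 3: the true graph.} Let $S$ be the set of endpoints of the edges of $G$ missing from $\pi$.
If $i$ is at distance more than $D$ from $S$ in $G$, its radius-$D$ ball is the same in $G$ and in
$G_\pi$, and has no cut node. If $w_{2D}(i)\le W'$ and $i$ is within distance $D$ of $v\in S$, then the
radius-$D$ ball around $v$ has at most $W'$ nodes. So, with high probability, at most $\eps n+W'|S|$
variables are within distance $D$ of $S$. Since $\E|S|\le2\eta n$, we get
$\E\max_F|\gap_F(G^\delta)-\gap_F(\pi)|=O(\eps)$. With Step 2, this gives
$\E_\btau\E\min_F\gap_F(G^\delta)=O(\eps)$. Fix $\btau$ achieving this bound, and exchange the minimum
and the expectation by Lemma \ref{lem:conc}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
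For a symmetric program, the point $J^{-1}\sum_j\tau_j^{-1}X^j\in K$ has the same objective and outputs
as $(X^1,\dots,X^J)$ has in the $\btau$-average. Conversely, $X$ corresponds to $(\tau_jX)_{j\le J}$.
The two programs thus have the same gap. Apply Proposition \ref{prop:main} with $\eps/2$, and then Lemma
\ref{lem:conc}(a) and Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BP}]
Apply Proposition \ref{prop:main} with a small $\eps'$, and let $(X^1,\dots,X^J)$ attain the maximum in
(\ref{eq:gap}). The value of the $\btau$-average is $J^{-1}\sum_j\SDP(\tau_jG)$. By Markov's inequality,
the expected fraction of $j$ for which $X^j$ is not $\eps$-optimal for $\tau_jG$ is at most $\eps'/\eps$.

By convexity, the average over $j$ of the loss of $X^j$ on $(\tau_jG,\tau_j\sigma)$ is at least the loss
of the averaged output. In expectation the latter is at least the loss of $F$ minus $C\eps'$, where $C$
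depends only on $\Loss$. By (T1), the expected loss of $F$ is at least $\Risk(\delta)-o(1)$. Each
$(\tau_jG,\tau_j\sigma)$ has the law of $(G,\sigma)$. The left side in the theorem is therefore at least
$\Risk(\delta)-C\eps'-C\eps'/\eps-o(1)$. Since $\delta<\eps'$, this exceeds $\Risk_{\rm BP}-\eps$ for small
$\eps'$.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:equiv} and \ref{lem:conc}}

\begin{proof}[Proof of Lemma \ref{lem:equiv}]
Averaging over automorphisms, we may write $u_\bi(\pi)=\sum_H\beta(\bi,H)\ind\{H\subseteq\pi\}$ with
invariant coefficients. The orbit of $(\bi,H)$ is determined by its \emph{pattern}, the isomorphism type
of the graph formed by $H$ and the $k$ roots, with classes and colors. So $u_\bi(\pi)$ is a linear
combination of numbers of root-preserving embeddings into $G_\pi$ of patterns with at most $D$ edges.

Multiply the embedding numbers of the connected components of a pattern. The result is the embedding
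number of the pattern, plus those of patterns obtained by gluing components together. By induction on the
number of components, $u_\bi(\pi)$ is a polynomial in embedding numbers of connected patterns with at most
$D$ edges. With no root, such a number does not depend on $\bi$. With one root, it is determined by a
decorated ball. With more roots, it is zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
For (a), let $G^+$ be the graph of the model with constant weights $\max\psi_a$. Obtain $G$ from it by
thinning, using the labels and a uniform variable on each factor. We apply the Efron--Stein inequality.
Resampling the label and reveal bit of $i$ affects only variables within distance $r+2$ of $i$ in $G^+$.
Resampling the factors of kind $a$ on one of the $n^{k_a}$ tuples has an effect with probability at most
$Cn^{1-k_a}$, and then only near that tuple. Balls in $G^+$ have bounded second moments, so
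$\Var f\le Cn\cdot n^{-2}$.

For (b), reveal the edges one at a time. Two choices of the next edge can be coupled so that the wirings
differ in two edges. Azuma's inequality applies.
\end{proof}

\section{Quiet planting: Lemma \ref{lem:coupling}}

For a law $p$ on $[q]$ and a label $s$ in its support, define $\chi_p(s)\in\R^q$ by
\[
\chi_p(s)_b=\frac{\ind\{s=b\}-p(b)}{\sqrt{p(b)}}\quad\text{if }p(b)>0,
\qquad \chi_p(s)_b=0\quad\text{otherwise}.
\]
Then $\<\chi_p(s),\chi_p(s')\>=\ind\{s=s'\}/p(s)-1$. Hence every $f$ with $\E_pf=0$ satisfies
\begin{equation}\label{eq:chi}
f(s)=\<\E_p[f\chi_p],\chi_p(s)\>,\qquad \E_pf^2=|\E_p[f\chi_p]|^2 .
\end{equation}
The first ingredient says that side information makes the BP fixed point stable. Let $p_i$ be the law of
$\sigma_i$ given $T^\delta$, and let $\chi_i=\chi_{p_i}(\sigma_i)$.

\begin{lemma}\label{lem:stable}
For almost every $\delta\in(0,1)$, almost surely,
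$\sum_j|\E[\chi_i\chi_j^\top\mid T^\delta]|^2<\infty$ for every variable $i$.
\end{lemma}

The second ingredient says that stability implies quietness. Fix a finite set of colors, laws $p_\cl$ on
$[q]$, matrices $\Gamma_\cl^\pm\succeq I$, and constants $B_0$ and $\eta_0\in(0,1)$. In a $B_0$-bounded
frame, for $h\in\cH_\cl^\pm$, write $p_h=p_\cl$, $\chi_h=\chi_{p_\cl}$, $\Gamma_h=\Gamma_\cl^\pm$ and
$\bar\Gamma_h=\Gamma_\cl^\mp$. Suppose that each node $v$ carries a law $\nu_v$ of labels $(s_h)_{h\in v}$
with marginals $p_h$. Suppose also that the matrices $C_{hh'}=\E_{\nu_v}[\chi_h(s_h)\chi_{h'}(s_{h'})^\top]$
satisfy
\begin{equation}\label{eq:stab}
\sum_{h'\in v\setminus\{h\}}C_{hh'}\,\bar\Gamma_{h'}\,C_{hh'}^\top\preceq\Gamma_h-\tfrac12I
\qquad\text{for all }h\in v .
\end{equation}
Round the numbers $M_\cl p_\cl(b)$ up or down to integers $M_{\cl,b}$ with sum $M_\cl$. Define a law $P$ on
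wirings in three steps.
\begin{enumerate}
\item Draw labels independently from the laws $\nu_v$. Then \emph{refresh} each $s_h$ independently with
probability $\eta_0$, replacing it by a new sample from $p_h$.
\item Condition on the event $\cE$ that each label $b$ occurs $M_{\cl,b}$ times in each set $\cH_\cl^\pm$.
\item Choose $\pi$ uniformly among the wirings that join equal labels.
\end{enumerate}

\begin{lemma}\label{lem:lowdeg}
There is $B$, depending only on the fixed data, such that $\Pr(\cE)\ge n^{-B}$ and $P$ is $B$-quiet.
\end{lemma}

We combine these two lemmas before proving them.

\begin{proof}[Proof of Lemma \ref{lem:coupling}]
Take $\delta$ as in Lemma \ref{lem:stable}, a large $\Delta$ and a small $\eta_0$. Give each half-edge the
label of the variable on its edge.

\emph{Stability on the tree.} Condition on $T^\delta$. Let $\mu_v$ be the law of the labels at a node $v$,
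with marginals $p^T_h$, and let $C^T_{hh'}$ be the corresponding correlation matrices. Reset $C^T_{hh'}=0$ at
nodes of degree above $\Delta$. For a half-edge $h$ at $v$, consider the paths that enter $v$ through $h$,
cross one or more nodes, and stop on an edge. Let ${\sf M}$ be the product of the matrices $C^T$ along such a
path, and set $\Gamma^T_h=I+\sum{\sf M}{\sf M}^\top$, summing over these paths.

By (T3) and (\ref{eq:chi}), ${\sf M}$ is either zero or $\E[\chi_i\chi_j^\top\mid T^\delta]$, where $i,j$ are
the variables on the first and last edges. Each $j$ arises from at most $\Delta$ paths with ${\sf M}\ne0$. So
$\Gamma^T_h$ is finite by Lemma \ref{lem:stable}. Writing $\bar h'$ for the partner of $h'$, we have
\begin{equation}\label{eq:lyap}
\sum_{h'\in v\setminus\{h\}}C^T_{hh'}\,\Gamma^T_{\bar h'}\,(C^T_{hh'})^\top=\Gamma^T_h-I .
\end{equation}

\emph{Finite depth.} As $\varrho\to\infty$, the color of the root edge generates the $\sigma$-field of the
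edge-rooted tree. We can therefore choose functions $p_\cl$ and $\Gamma^\pm_\cl\succeq I$ of the color that
converge in probability to $p^T_h$ and to the two matrices $\Gamma^T$ of that edge. We can also arrange that
$p_\cl$ and $p_h^T$ have the same support with probability tending to one.

For a node $v$, let $\mu_v^\varrho$ be the law, on the tree, of its labels given its type. By martingale
convergence, $\mu_v^\varrho\to\mu_v$. Define $\nu_v$ by sampling from $\mu_v^\varrho$ and applying, at each
half-edge, an optimal coupling from its marginal to $p_h$. Then $\nu_v$ depends only on the type and tends to
$\mu_v$ in probability. At nodes of degree at most $\Delta$, its matrices $C_{hh'}$ tend to $C^T_{hh'}$,
because the supports agree. By (\ref{eq:lyap}) and (T2), the probability that a typical node has degree at
most $\Delta$ and violates (\ref{eq:stab}) tends to zero.

For every type that violates (\ref{eq:stab}), redefine $\nu_v=\bigotimes_hp_h$. Its matrices $C_{hh'}$
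vanish, so (\ref{eq:stab}) now holds everywhere. Take $\Delta$ large and then $\varrho$ large. Samples from
$\mu_v^\varrho$ and $\nu_v$ can then be coupled so that, in expectation, at most $\eta_0n$ half-edges of $G$
change label.

Let $\cC$ be a finite set of colors of positive frequency that covers all but $\eta_0n$ edges in expectation.
Discarding the other half-edges only removes terms from (\ref{eq:stab}). By (T1), the frame is $B_0$-bounded
with high probability, for some $B_0$. Lemma \ref{lem:lowdeg} then provides a quiet law $P$ determined by
$\cD$. On the exceptional event, let $\pi$ be the true wiring.

\emph{Coupling the labels.} Given $\cD$, the true label vectors are invariant in law under permutations of the
nodes within types. By (T1), their empirical law within a type tends to $\mu^\varrho_v$. They can thus be
coupled with independent samples from the $\mu_v^\varrho$ so that $o(n)$ labels differ in expectation. Passing
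to $\nu_v$ and refreshing changes at most $C\eta_0n$ more, where $C$ depends only on the model.

Marton's inequality \cite{Mar86} couples a product law on $N$ coordinates with its conditioning on $\cE$ at
expected Hamming distance at most $\sqrt{(N/2)\log(1/\Pr(\cE))}$. Here this is $o(n)$. So the true labeling and
the labeling underlying $P$ can be made to differ on at most $C\eta_0n$ half-edges in expectation.

\emph{Coupling the wirings.} In the model, the probability of an outcome depends on how the half-edges are
joined only through the labels seen by the ports of the factors. By (R), given $\cD$ and the labels of all
half-edges, the true wiring is therefore uniform among those that join equal labels.

For a color and a label, let $(U,V)$ and $(U',V')$ be the sets to be matched under the two labelings. Choose
$U_0\subseteq U\cap U'$ and $V_0\subseteq V\cap V'$ of equal size, as large as possible. Given a uniform matching
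of $(U,V)$, keep its edges inside $U_0\times V_0$ and complete them at random. This yields a uniform matching of
$(U_0,V_0)$, and loses at most $2|U\setminus U_0|$ edges. The same holds for $(U',V')$. Couple the two induced
matchings to be equal, and sum over colors and labels. The wirings then differ in at most four edges per
differing label. Taking $\eta_0$ small finishes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:stable}}

Let $o$ be the root. Reveal the label of $j$ when an independent uniform variable is at most $\delta$. Then
$p_o$ is a martingale in $\delta$, and $\varphi(\delta)=\E|p_o|^2$ is nondecreasing. Fix a point of
differentiability $\delta$, and let
\[
V_j=\sum_b\Var\big(\Pr(\sigma_o=b\mid T^\delta,\sigma_j)\,\big|\,T^\delta\big).
\]
The increment $\varphi(\delta+x)-\varphi(\delta)$ is the mean squared change of $p_o$. It can only decrease if
we use just the newly revealed labels in a fixed ball around $o$. Let $N$ be the number of variables in this
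ball, and let $x'=x/(1-\delta)$. Keeping only the events on which exactly one new label appears in the ball gives
\[
\varphi(\delta+x)-\varphi(\delta)\ge\E\Big[x'(1-x')^N\sum_{j\text{ in the ball}}V_j\Big].
\]
Divide by $x$, let $x\downarrow0$, and then let the radius grow. This gives $\E\sum_jV_j\le\varphi'(\delta)<\infty$.
By (\ref{eq:chi}), $|\E[\chi_o\chi_j^\top\mid T^\delta]|^2$ is at most $V_j$ divided by the smallest positive
entry of $p_o$. This proves the claim at the root, and (T2) extends it to all variables.\qed

\subsection{Proof of Lemma \ref{lem:lowdeg}}

By Chebyshev's inequality, the following holds with probability at least $1/2$. In each $\cH_\cl^\pm$, at least
$\eta_0M_\cl/2$ labels are refreshed, and the counts of the other labels are within $C\sqrt n$ of the proportions
$p_\cl$. By Stirling's formula, the refreshed labels then produce $\cE$ with probability at least $n^{-C}$.

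Refreshing multiplies $C_{hh'}$ by $(1-\eta_0)^2$ and so preserves (\ref{eq:stab}). From now on, $C_{hh'}$ refers
to the refreshed labels. Let $1\le D\le n/B$, with $B$ large, and let $\Lambda$ be the supremum of $|\E_Pf|$ over
polynomials of degree at most $D$ with $\|f\|_{L^2(Q)}=1$.

\paragraph{Reduction to a sum over partial matchings.}
We use the following facts about the symmetric group $S_M$ \cite{Sag01}. Say that the irreducible representation
$\lambda=(M-j,\lambda')$ has \emph{level} $j$. The permutation representation on $j$-tuples of distinct points
contains only levels at most $j$, and it contains $\lambda=(M-j,\lambda')$ with multiplicity $\dim\lambda'$.
Counting standard tableaux gives $\dim\lambda\le\binom Mj\dim\lambda'$.

Identify wirings with elements of $\prod_\cl S_{M_\cl}$. Polynomials of degree at most $D$ involve only levels
$(j_\cl)$ with $\sum_\cl j_\cl\le D$. Fix such levels. Let $\mathsf A(U,V)=P(\pi U=V)$, where $U$ and $V$ list
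$j_\cl$ distinct half-edges from each $\cH^+_\cl$ and each $\cH^-_\cl$ respectively. Let $\Pi$ project functions
of such lists onto level $(j_\cl)$. By Plancherel's formula and the facts above, the part of ${\rm d}P/{\rm d}Q$ at
this level has squared norm at most
\begin{equation}\label{eq:planch}
\prod_\cl\frac{M_\cl^{j_\cl}}{j_\cl!}\cdot|\Pi\mathsf A\Pi|^2 .
\end{equation}
Moreover, $\Pi$ annihilates every function that does not depend on some entry of the list.

Given the labels, $\pi U=V$ has probability $\ind\{s_U=s_V\}\prod_{\cl,b}1/(M_{\cl,b})_{j_{\cl,b}}$, where
$j_{\cl,b}$ counts the entries of $U$ with color $\cl$ and label $b$. A Gamma variable $\gamma$ of shape $M+1$ has
$\E\gamma^{-j}=1/(M)_j$ for $j\le M$. For $p_\cl(b)>0$, take independent Gamma variables $\gamma_{\cl,b}$ of shape
$M_{\cl,b}+1$, and put $\xi_{\cl,b}=M_\cl p_\cl(b)/\gamma_{\cl,b}$. Otherwise put $\xi_{\cl,b}=1$. Then
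\[
\mathsf A(U,V)=\prod_\cl M_\cl^{-j_\cl}\;\E_\xi\,\E\Big[\prod_{l}
\frac{\xi_{\cl_l,s_{U_l}}\ind\{s_{U_l}=s_{V_l}\}}{p_{\cl_l}(s_{U_l})}\ \Big|\ \cE\Big],
\]
where $\cl_l$ is the color of the $l$th entry. The kernel $\xi_{\cl,s}\ind\{s=s'\}/p_\cl(s)$ differs from
$\chi_{p_\cl}(s)^\top\diag(\xi_\cl)\chi_{p_\cl}(s')$ by a function of $s$ plus a function of $s'$. Replacing the
first kernel by the second thus leaves $\Pi\mathsf A\Pi$ unchanged, and we may then drop $\Pi$ in
(\ref{eq:planch}). For a partial matching $H$, put
\[
W_\xi(H)=\prod_{hh'\in H}\chi_h(s_h)^\top\diag(\xi_{\cl(h)})\,\chi_{h'}(s_{h'}),\qquad
M^{-H}=\prod_{hh'\in H}M_{\cl(h)}^{-1},
\]
and let $\|w\|_*^2=\sum_{|H|\le D}M^{-H}|w(H)|^2$. Each $H$ arises from $\prod_\cl j_\cl!$ pairs $(U,V)$, so we have
shown that $\Lambda\le\|\E_\xi\E[W_\xi\mid\cE]\|_*$.

\paragraph{Removing the conditioning.}
We write $\ind_\cE$ as a Fourier integral. There is one angle $\theta^\pm_\cl(b)\in[-\pi,\pi]$ for each color, side
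and label in the support of $p_\cl$, except that one such label per color has its angles fixed at zero. For
$h\in\cH_\cl^\pm$ let $\theta_h=\theta_\cl^\pm$. With $\theta$ uniform, Minkowski's inequality gives
\begin{equation}\label{eq:fourier}
\Lambda\le n^C\,\E_{\theta,\xi}\|w_{\theta,\xi}\|_*,\qquad
w_{\theta,\xi}(H)=\E\Big[W_\xi(H)\prod_he^{{\rm i}\theta_h(s_h)}\Big].
\end{equation}
The nodes are independent in the last expectation. Because of the refreshing, a node $v$ not touched by $H$
contributes a factor of modulus at most
$\prod_{h\in v}(1-\eta_0+\eta_0|\E_{p_h}e^{{\rm i}\theta_h}|)\le\prod_{h\in v}e^{-c|\theta_h|^2}$. For large $B$,
untouched nodes hold at least half of each $\cH^\pm_\cl$. Together they contribute at most $e^{-c_1n|\theta|^2}$, for
a constant $c_1>0$.

Let $\zeta>0$ be a small constant, chosen below. We have
$|w_{\theta,\xi}(H)|\le(C+C|\xi|)^De^{-c_1n|\theta|^2}$ and $\sum_{|H|\le D}M^{-H}\le(Cn/D)^D$. Also
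$\E|\xi|^{2D}\le C^D$ and $\Pr(\|\xi-1\|_\infty>\zeta)\le Ce^{-cn}$. By Cauchy--Schwarz, the region where
$|\theta|>\zeta$ or $\|\xi-1\|_\infty>\zeta$ contributes at most $(Cn/D)^De^{-cn}$ to the expectation in
(\ref{eq:fourier}). This is at most one if $B$ is large in terms of $\zeta$.

\paragraph{Counting paths.}
Now let $|\theta|\le\zeta$ and $\|\xi-1\|_\infty\le\zeta$. Call a node \emph{special} if its degree in $H$ is one or at
least three. The edges of $H$ split uniquely into paths between special nodes and cycles without special nodes. A node
$v$ of degree two, met through $h$ and $h'$, contributes the matrix
\[
C^\theta_{hh'}=\E\Big[\chi_h(s_h)\chi_{h'}(s_{h'})^\top\prod_{g\in v}e^{{\rm i}\theta_g(s_g)}\Big]=C_{hh'}+O(\zeta).
\]
For a path or cycle, let ${\sf M}$ be the alternating product of these matrices and the matrices $\diag(\xi_\cl)$ of its
edges. A special node contributes a tensor of $\ell^1$ norm at most $\omega_v$, where $\omega_v=C$ in general. For degree
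one we may take $\omega_v=C|\theta|$, since $\E\chi_h(s_h)=0$. Therefore
\begin{equation}\label{eq:w}
|w_{\theta,\xi}(H)|\le e^{-c_1n|\theta|^2}\prod_{v\text{ special}}\omega_v
\prod_{\text{paths}}|{\sf M}|\prod_{\text{cycles}}|\Tr{\sf M}| .
\end{equation}

Put $\tilde C_{hh'}=C^\theta_{hh'}\diag(\xi_{\cl(h')})$. For small $\zeta$, (\ref{eq:stab}) gives
$\sum_{h'}\tilde C_{hh'}\bar\Gamma_{h'}\tilde C_{hh'}^*\preceq\vartheta\,\Gamma_h$ with a constant $\vartheta<1$. Consider
the paths $H'$ with two given end half-edges and $j$ interior nodes. At each interior node, the entering half-edge has at
most $M_\cl$ choices, each with weight $1/M_\cl$. The leaving half-edge is summed using the inequality just stated. The last
edge is forced and leaves a factor $1/M_\cl\le C/n$. Summing from the last node to the first, and using
$\Gamma^\pm_\cl\succeq I$, we obtain
\[
\sum_{H'}M^{-H'}|{\sf M}|^2\le C\vartheta^j/n .
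\]
So the paths between two given half-edges have total weight at most $C_1/n$, for a constant $C_1$. A cycle is a path
between two half-edges of one node. Single cycles thus have total weight at most $C$, and collections of cycles at most $e^C$.

The paths of $H$ are specified by the set of their $2j\le2D$ end half-edges, a pairing of this set, and a path for each pair.
There are at most $(2D)^j$ pairings. Each end half-edge therefore costs a factor $z=\sqrt{2C_1D/n}\le1$. A node holds zero,
one, or at least three of them. Summing the square of (\ref{eq:w}) gives
\[
\|w_{\theta,\xi}\|_*^2\le e^{C-2c_1n|\theta|^2}\big(1+C|\theta|^2z+Cz^3\big)^{Cn}
\le\exp\big(C+CD^{3/2}n^{-1/2}\big),
\]
since $z$ is small when $B$ is large. Together with (\ref{eq:fourier}), this proves (\ref{eq:quiet}).\qed

\section{Transfer of SDP values: Lemmas \ref{lem:noise} and \ref{lem:transfer}}

Let $\Tor=\R/\mathbb Z$. Let $\omega\in\Tor^N$ have independent coordinates, each zero with probability $e^{-t}$ and uniform
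otherwise. Define $\sT_tf(x)=\E f(x+\omega)$. A function on $\Tor^N$ has degree at most $D$ if it is a sum of functions of at
most $D$ coordinates. The operator $\sT_t$ multiplies the degree-$j$ part of the Efron--Stein decomposition by $e^{-tj}$. The
following lemma is proved in Appendix \ref{app:roots}.

\begin{lemma}\label{lem:torus}
For $t\in(0,1]$ there are $C_t,c_t>0$ such that the following holds for all $N,R,D$. If $A$ is a measurable $R\times R$ matrix
function on $\Tor^N$ with $0\preceq A\preceq I$, then some $\tilde A\succeq0$ of degree at most $D$ satisfies
$\|\sT_tA-\tilde A\|_{L^4}\le C_tRe^{-c_tD}$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:noise}}

Give each half-edge an independent uniform position $x_h\in\Tor$. For each color, read the elements of $\cH_\cl^+$ as opening
brackets and those of $\cH_\cl^-$ as closing brackets, and match the brackets around the circle. The resulting wiring $\pi(x)$ is
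equivariant under permutations of each $\cH^\pm_\cl$, so it has law $Q$. Define
\[
\cT f(\pi)=\E\big[f(\pi(x+\omega))\mid\pi(x)=\pi\big].
\]
This operator preserves $Q$ and commutes with those permutations.

Suppose a function of $\pi$ is invariant under the permutations that fix a set $S$ of half-edges pointwise. Then it depends only
on the edges of $\pi$ inside $S$, so it has degree at most $|S|/2$. Applied to $\cT\ind\{H\subseteq\pi\}$, this proves (a). It
also shows that conditional expectation given $\pi(x)$ maps functions of $x$ of degree at most $D$ to polynomials of degree at most
$D$. This map preserves positive semidefiniteness and contracts $L^2$ and $L^4$. Thus (c) follows by truncating the Efron--Stein
decomposition, and (d) follows from Lemma \ref{lem:torus}.

By symmetry, the probability in (b) is the unconditional probability that a fixed opening bracket $h$ changes partner. For fixed
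$j$ and $M_\cl\to\infty$, the $j$ brackets after $h$ become independent fair signs. The partner of $h$ is therefore among them
except with probability $O(j^{-1/2})$. In that case the partner is unchanged unless one of these $j+1$ brackets moves, or another
bracket lands in the arc they span. This has probability at most $(2j+1)t$. Take $j=\lceil t^{-2/3}\rceil$.\qed

\subsection{Proof of Lemma \ref{lem:transfer}}

Assume $\eps\le1$. Let $\val(\pi)=\max_X\Psi(\pi,X)$ and $v=\E_Q\val$.

\paragraph{Normalization.}
We work with the spectrahedron that projects onto $K$. There are finitely many wirings, so a large enough bound on the trace changes
no value and adds one to the size. Restrict the matrices to the range of a feasible point of maximal rank. Apply a congruence that
sends the feasible point of maximal determinant to $I$. The first-order condition at $I$ shows that the trace is now constant on the
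feasible set. After rescaling, the feasible set is
\[
\{Z\in\cL:\ Z\succeq0,\ \Tr Z=1\},
\]
where $\cL\ni I$ is a linear space of symmetric $R\times R$ matrices and $R\le e^{cn}+1$. We can write $\Psi(\pi,Z)=\<Y(\pi),Z\>$ with
$Y(\pi)\in\cL$. The feasible set spans $\cL$, so $Y$ has degree at most $B$. The point $(I+V)/R$ is feasible for traceless $V\in\cL$
with $|V|\le1$. This gives $|\Tr Y|\le BR$ and $|Y|\le3BR$.

By Lemma \ref{lem:noise}(b), we can choose $t$ such that, for every $\pi$,
\begin{equation}\label{eq:stay}
\E_{\pi'\sim\cT(\pi,\cdot)}\max_Z|\Psi(\pi,Z)-\Psi(\pi',Z)|\le\eps .
\end{equation}
Let $D=\lfloor\alpha n\rfloor$. Call a function \emph{negligible} if its $L^4(Q)$ norm is at most $CR^{10}e^{-c_tD}$. For small $\alpha$,
the function $\ind\{|\val-v|>\eps\}$ is negligible by Lemma \ref{lem:conc}(b). Also take $\alpha$ so small that $4\alpha\le1/B$ and
$B(4\alpha)^{3/2}\le c_t\alpha$.

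Let $\Delta$ be a negligible polynomial of degree at most $2D$. Applying (\ref{eq:quiet}) to $|\Delta|^2$ and to $\cT|\Delta|^2$, we get
\begin{equation}\label{eq:negl}
R^2\,\E_P\big[|\Delta|^2+\cT|\Delta|^2\big]\le Cn^BR^{22}e^{-c_t\alpha n}\to0,
\end{equation}
provided that $c<c_t\alpha/22$.

\paragraph{Upper bound.}
Put $\bar v(\pi)=\max(\val(\pi),v+\eps)$, and let $\Pi$ be the orthogonal projection onto $\cL$. The point $I/R$ is strictly feasible.
By duality there is $A(\pi)\succeq0$ with $\Pi A(\pi)=\bar v(\pi)I-Y(\pi)$. Since $I\in\cL$, we have $\Tr A\le(2B+1)R$. Lemma
\ref{lem:noise}(d) gives $\tilde A\succeq0$ of degree at most $D$ with $\tilde A-\cT A$ negligible. Consider
\[
\Delta=\Pi\tilde A-(v+\eps)I+\cT Y=\Pi(\tilde A-\cT A)+\cT(\bar v-v-\eps)\,I .
\]
The first expression shows that $\Delta$ has degree at most $D$, and the second that it is negligible. For every $\pi$ and every feasible $Z$,
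\[
0\le\<\tilde A,Z\>\le v+\eps-\<\cT Y,Z\>+|\Delta| .
\]
With (\ref{eq:stay}), this gives $\val\le v+2\eps+|\Delta|$ everywhere. By (\ref{eq:negl}), $\E_P\val\le v+2\eps+o(1)$.

\paragraph{Lower bound.}
Let $Z(\pi)$ be optimal. Take $\tilde Z\succeq0$ of degree at most $D$ with $\tilde Z-\cT Z$ negligible. Let $\hat Z$ be the orthogonal
projection of $\tilde Z$ onto the affine space $\{Z\in\cL:\Tr Z=1\}$. This space contains $\cT Z$, so both $\hat Z-\cT Z$ and the polynomial
$\Delta=\tilde Z-\hat Z$ are negligible. The matrix $(\hat Z+|\Delta|I)/(1+R|\Delta|)$ is feasible. Hence, everywhere,
\begin{equation}\label{eq:primal}
\val\ge\<Y,\hat Z\>-2BR|\Delta| .
\end{equation}

Let $g=\<Y,\hat Z\>-v+3\eps$, which has degree at most $D+B$, and let $g_0=(\<Y,\cT Z\>-v+3\eps)_+$. By (\ref{eq:stay}),
$\<Y,\cT Z\>\ge\val-2\eps$. So the positive part has no effect unless $\val<v-\eps$, and $g-g_0$ is negligible. The function $g_0$ is
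nonnegative and bounded. The scalar case of Lemma \ref{lem:noise}(d) gives $\tilde g\ge0$ of degree at most $D$ with $\cT g_0-\tilde g$
negligible. Thus $\cT g-\tilde g$ is a negligible polynomial, and (\ref{eq:negl}) gives $\E_P\cT g\ge-o(1)$. Finally, by (\ref{eq:stay}),
(\ref{eq:primal}) and (\ref{eq:negl}),
\[
\E_P\val\ge\E_P\cT\val-\eps\ge\E_P\cT g+v-4\eps-2BR\,\E_P\cT|\Delta|\ge v-4\eps-o(1).
\]
This completes the proof.\qed

\appendix
\section{Polynomial square roots: Lemma \ref{lem:torus}}\label{app:roots}

A \emph{root} is a bounded measurable function $f$ on $\Tor^N$ whose values are linear maps from $\R^R$ to a separable Hilbert space $\cH$.
Write $[f]=f^*f$. Let $\sU_tf(x)$ be the function $\omega\mapsto f(x+\omega)$, viewed as a map into $L^2(\omega;\cH)$, where $\omega$ is the
noise of duration $t$. Then $[\sU_tf]=\sT_t[f]$.

Let $\sN$ multiply the degree-$j$ Efron--Stein part in $\omega$ by $j$. For $s<0$, let $\sT_s$ be the inverse of $\sT_{-s}$. The operators
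$\sT_s$ act on $x$, and they commute with $\sU_t$ and $\sN$.

\begin{lemma}\label{lem:onecoord}
Let $0<t\le1$. Suppose that either $s\ge0$ and $\mu=1+s/t$, or $s<0$ and $\mu=1-(1+2t)|s|/t>0$. Then, pointwise,
\[
[\mu^{\sN/2}\,\sU_t\sT_sf]\preceq\sT_{t+s}[f].
\]
\end{lemma}
\begin{proof}
By evaluating on a vector of $\R^R$, we may assume that $f$ takes values in $\cH$. The operators on both sides are tensor products. Treating one
coordinate at a time, we may also assume $N=1$. Let $\bar f=\int f$ and
\[
V_t=\sT_t|f|^2-|\sT_tf|^2=(1-e^{-t})\int|f-\bar f|^2+e^{-t}(1-e^{-t})\,|f(x)-\bar f|^2 .
\]
The two sides of the claim are $|\sT_{t+s}f|^2+\mu e^{-2s}V_t$ and $|\sT_{t+s}f|^2+V_{t+s}$. Comparing coefficients, it suffices that
\[
\mu\le\min(1,e^s)\Big(1+\frac{e^s-1}{1-e^{-t}}\Big).
\]
In both cases this follows from $e^s\ge1+s$ and $t/(1+t)\le1-e^{-t}\le t$.
\end{proof}

\begin{lemma}\label{lem:smooth}
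Let $t$ and $A$ be as in Lemma \ref{lem:torus}, let $s=t/200$, and let $p=2^J$ with $J\ge1$. There is a root $g$ such that, pointwise and with
$C$ universal,
\[
[g]\preceq e^{Cp}I,\qquad \|\sT_tA-[\sT_sg]\|_{\rm op}\le C\,2^{-p}.
\]
\end{lemma}
\begin{proof}
For $0\le j\le J$ we construct positive definite functions $A_j$, roots $g_j$ and numbers $\beta_j$ such that
\begin{equation}\label{eq:state}
(1-\eta_j)A_j\preceq[\sT_{s_j}g_j]\preceq A_j,\qquad \sT_{s_j}[g_j]\preceq e^{\beta_j}A_j .
\end{equation}
The parameters are $\eta_j=\frac14\,2^{-2^j}$ and
\[
s_0=\frac t{2p},\qquad s_j=\frac t{200}\,2^{2(j-J)/3}\ \ (1\le j\le J),\qquad
t_j=\frac t{10}\,2^{(j-J)/3}\ \ (0\le j<J).
\]

\emph{Initial root.} Put $u=s_0$ and $\lambda_l=4\cdot2^{-l}$. Define $E_0=A$, $H_l=E_l-E_l^2/(2\lambda_l)$ and $E_{l+1}=\sT_uH_l$. The map
$x\mapsto x-x^2/(2\lambda)$ sends $[0,\lambda]$ into $[0,\lambda/2]$. Hence $0\preceq E_l\preceq\lambda_lI$ and $H_l^2\preceq E_l^2$. Telescoping gives
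\begin{equation}\label{eq:tele}
\sT_{t/2}A=E_p+\sum_{l=0}^{p-1}\sT_{(p-l)u}\frac{E_l^2}{2\lambda_l}.
\end{equation}
Let $\kappa=32\cdot2^{-p}$, and set
\[
A_0=\sT_{t/2}A+\kappa I,\qquad
g_0=\sqrt\kappa\,I\oplus\bigoplus_{l=1}^{p-1}\sU_{(p-l)u}\frac{H_{l-1}}{\sqrt{2\lambda_l}} .
\]
By (\ref{eq:tele}), $A_0-[\sT_ug_0]=E_p+\sT_{t/2}(A^2)/8$, which lies between $0$ and $A_0/8$. The $l$th term of $\sT_u[g_0]$ is at most twice the
$(l-1)$th term of the sum in (\ref{eq:tele}). So $\sT_u[g_0]\preceq2A_0$, and (\ref{eq:state}) holds with $\beta_0=\log2$.

\emph{Squaring the error.} Assume (\ref{eq:state}) for $j$. Let $b=\sT_{s_j}g_j$ and $S=A_j^{-1/2}[b]A_j^{-1/2}$. The root
$f=bA_j^{-1/2}S^{-1/2}A_j^{1/2}$ satisfies
\[
[f]=A_j,\qquad [f-b]=A_j^{1/2}(I-S^{1/2})^2A_j^{1/2}\preceq\eta_j^2A_j .
\]
Define
\[
A_{j+1}=\sT_{t_j}A_j=[\sU_{t_j}f],\qquad
L=\frac{\beta_j+2\log(1/\eta_j)}{\log(1+s_j/t_j)},\qquad
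g_{j+1}=\ind\{\sN\le L\}\,\sU_{t_j}\sT_{-s_{j+1}}f .
\]
By the first case of Lemma \ref{lem:onecoord},
\[
[\ind\{\sN>L\}\sU_{t_j}b]\preceq(1+s_j/t_j)^{-L}e^{\beta_j}A_{j+1}=\eta_j^2A_{j+1}.
\]
Also $[\sU_{t_j}(f-b)]\preceq\eta_j^2A_{j+1}$. By the triangle inequality,
\[
0\preceq A_{j+1}-[\sT_{s_{j+1}}g_{j+1}]=[\ind\{\sN>L\}\sU_{t_j}f]\preceq4\eta_j^2A_{j+1}=\eta_{j+1}A_{j+1}.
\]
Since $(1+2t_j)s_{j+1}/t_j<1/2$, the second case of Lemma \ref{lem:onecoord} gives
\begin{equation}\label{eq:gbound}
[g_{j+1}]\preceq e^{\beta_{j+1}}\,\sT_{t_j-s_{j+1}}A_j,\qquad
\beta_{j+1}:=-L\log\Big(1-(1+2t_j)\frac{s_{j+1}}{t_j}\Big).
\end{equation}
This proves (\ref{eq:state}) for $j+1$.

\emph{Growth of the constants.} We have $\log(1+x)\ge x/(1+x)$, and $-\log(1-x)\le x(1+x)$ for $x\le1/2$. Therefore
\[
\frac{\beta_{j+1}}{s_{j+1}}\le\frac{\beta_j+6\cdot2^j}{s_j}
\Big(1+\frac{s_j}{t_j}\Big)(1+2t_j)\Big(1+\frac{2s_{j+1}}{t_j}\Big).
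\]
The sums of $s_j/t_j$, of $t_j$ and of $s_{j+1}/t_j$ are bounded by universal constants, and $\sum_j2^j/s_j\le Cp/t$. Hence $\beta_J\le Cp$.

Finally, $t'=t/2-\sum_jt_j$ is positive. Take $g=\sU_{t'}g_J$. We have $\sT_{t'}A_J=\sT_tA+\kappa I$, $s_J=s$ and $\eta_J\le2^{-p}$. The two claims
follow from (\ref{eq:gbound}) and (\ref{eq:state}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:torus}]
Take $g$ from Lemma \ref{lem:smooth}. In the Hilbert--Schmidt norm, $\|g\|_{L^\infty}\le\sqrt R\,e^{Cp}$. Let ${\sf S}(z)$ multiply the degree-$j$ part
in $x$ by $(\tanh z)^{2j}$. This operator contracts $L^2$ for $|{\rm Im}\,z|\le\pi/4$. For real $z$ it is a Markov operator, so it contracts $L^\infty$.
By Stein's interpolation theorem for analytic families of operators \cite{Ste56}, it contracts $L^{2/\vartheta}$ on the lines
$|{\rm Im}\,z|=\vartheta\pi/4$, for $0<\vartheta<1$. In particular, $\|{\sf S}(z)g\|_{L^8}\le\|g\|_{L^\infty}$ for $|{\rm Im}\,z|\le\pi/16$.

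The map $z(w)=\frac14{\rm artanh}\,w$ sends the unit disk into this strip and vanishes at $0$. Thus ${\sf S}(z(w))g=\sum_jw^jg^{(j)}$, where $g^{(j)}$
is real and has degree at most $j$. By Cauchy's estimate, $\|g^{(j)}\|_{L^8}\le\|g\|_{L^\infty}$. Choose $w_0\in(0,1)$ with $\tanh^2z(w_0)=e^{-s}$, and
let $b=\sum_{j\le D/2}w_0^jg^{(j)}$. Then
\[
\|b-\sT_sg\|_{L^8}\le\frac{\sqrt R\,e^{Cp}\,w_0^{D/2}}{1-w_0}.
\]
Take $p$ between $cD$ and $2cD$, with $c$ small in terms of $t$. The right side is then at most $C_t\sqrt R\,2^{-p}$. Also $|\sT_sg|\le C\sqrt R$ pointwise.
By H\"older's inequality and Lemma \ref{lem:smooth}, $\tilde A=[b]$ has the required properties. If $D$ is too small to allow $p\ge2$, take $\tilde A=0$ and
enlarge $C_t$.
\end{proof}

\section{Proof of Corollary \ref{cor:clique}}\label{app:clique}

We add side information to the second moment recursion of \cite{Mon15,HWX18}. Let $\nu_r$ be the law of the first $r$ generations of variables of $T^\delta$.
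Let $m_r$ be the posterior probability that the root has label $1$ given these generations, and let $u_r=\E m_r^2$. The observed subtrees of the children of
the root form a Poisson process. Its intensity is $b\,\nu_r$ if the root label is $0$, and $(b+(a-b)m_r)\,\nu_r$ if it is $1$. The likelihood ratio $\Lambda$
of these two laws therefore satisfies
\[
\E[\Lambda\mid\sigma_o=1]=\exp\big((a-b)^2u_r/b\big).
\]
If the root label is hidden, then $m_{r+1}\le\kappa\Lambda/(1-\kappa)$. Also $u_{r+1}=\kappa\,\E[m_{r+1}\mid\sigma_o=1]$. With $x_r=(1-\kappa)u_r/\kappa^2$, we obtain
\[
x_0\le1+\delta/\kappa,\qquad x_{r+1}\le e^{\lambda x_r}+\delta/\kappa .
\]
For $\lambda<1/e$ and small $\delta$, induction gives $x_r\le e$ for all $r$. For the square loss, it follows that
$\Risk(\delta)=\kappa-\lim_ru_r\ge\kappa-e\kappa^2/(1-\kappa)$. Now apply Theorem \ref{thm:BP}.\qed

\begin{thebibliography}{HKP+17}
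\small
\bibitem[AL07]{AL07} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 2007.
\bibitem[arX26]{BI26} Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence. Preprint, arXiv:2612.35578, 2026.
\bibitem[BBK+21]{BBKMW21} A.~S.~Bandeira, J.~Banks, D.~Kunisky, C.~Moore and A.~S.~Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. \emph{COLT}, 2021.
\bibitem[BC15]{BC15} C.~Bordenave and P.~Caputo. Large deviations of empirical neighborhood distribution in sparse random graphs. \emph{Probab. Theory Related Fields} 163, 2015.
\bibitem[BMR21]{BMR21} J.~Banks, S.~Mohanty and P.~Raghavendra. Local statistics, semidefinite programming, and community detection. \emph{SODA}, 2021.
\bibitem[BR20]{BR20} J.~Brown-Cohen and P.~Raghavendra. Extended formulation lower bounds for refuting random CSPs. \emph{SODA}, 2020.
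\bibitem[DdNS21]{DDNS21} J.~Ding, T.~d'Orsi, R.~Nasser and D.~Steurer. Robust recovery for stochastic block models. \emph{FOCS}, 2021.
\bibitem[DKMZ11]{DKMZ11} A.~Decelle, F.~Krzakala, C.~Moore and L.~Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E} 84, 2011.
\bibitem[EI20]{EI20} A.~Eskenazis and P.~Ivanisvili. Polynomial inequalities on the Hamming cube. \emph{Probab. Theory Related Fields} 178, 2020.
\bibitem[FJSW26]{FJSW26} D.~Fu, C.~Jones, Y.~Sohn and A.~S.~Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830, 2026.
\bibitem[FM17]{FM17} Z.~Fan and A.~Montanari. How well do local algorithms solve semidefinite programs? \emph{STOC}, 2017. arXiv:1610.05350.
\bibitem[HKP+17]{HKPRSS17} S.~B.~Hopkins, P.~K.~Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm and D.~Steurer. The power of sum-of-squares for detecting hidden structures. \emph{FOCS}, 2017.
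\bibitem[HS17]{HS17} S.~B.~Hopkins and D.~Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. \emph{FOCS}, 2017.
\bibitem[HWX18]{HWX18} B.~Hajek, Y.~Wu and J.~Xu. Recovering a hidden community beyond the Kesten--Stigum threshold in $O(|E|\log^*|V|)$ time. \emph{J. Appl. Probab.} 55, 2018.
\bibitem[IS24]{IS24} M.~Ivkov and T.~Schramm. Semidefinite programs simulate approximate message passing robustly. \emph{STOC}, 2024.
\bibitem[JMR16]{JMR16} A.~Javanmard, A.~Montanari and F.~Ricci-Tersenghi. Phase transitions in semidefinite relaxations. \emph{Proc. Natl. Acad. Sci. USA} 113, 2016.
\bibitem[KL26]{KL26} P.~K.~Kothari and A.~D.~Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.
\bibitem[KY24]{KY24} D.~Kunisky and X.~Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. arXiv:2404.17012, 2024.
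\bibitem[LRS15]{LRS15} J.~R.~Lee, P.~Raghavendra and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.
\bibitem[Mar86]{Mar86} K.~Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory} 32, 1986.
\bibitem[Mon08]{Mon08} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommun.} 19, 2008.
\bibitem[Mon15]{Mon15} A.~Montanari. Finding one community in a sparse graph. \emph{J. Stat. Phys.} 161, 2015.
\bibitem[MOSW22]{MOSW22} A.~Musipatla, R.~O'Donnell, T.~Schramm and X.~Wu. The SDP value of random 2CSPs. \emph{ICALP}, 2022.
\bibitem[MS16]{MS16} A.~Montanari and S.~Sen. Semidefinite programs on sparse random graphs and their application to community detection. \emph{STOC}, 2016.
\bibitem[MW22]{MW22} A.~Montanari and A.~S.~Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996, 2022.
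\bibitem[Ope26]{Ope26} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, \texttt{github.com/openai/math}, October 2026.
\bibitem[Sag01]{Sag01} B.~E.~Sagan. \emph{The Symmetric Group}, second edition. Springer, 2001.
\bibitem[Ste56]{Ste56} E.~M.~Stein. Interpolation of linear operators. \emph{Trans. Amer. Math. Soc.} 83, 1956.
\bibitem[SW25]{SW25} Y.~Sohn and A.~S.~Wein. Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407, 2025.
\bibitem[Yan91]{Yan91} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43, 1991.
\end{thebibliography}

\end{document}
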